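\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem*{old}{Theorem}
\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}\newcommand{\OO}{\mathcal O}
\newcommand{\q}{\mathfrak q}\newcommand{\p}{\mathfrak p}\newcommand{\n}{\mathfrak n}
\newcommand{\RG}{\mathrm R\Gamma}\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\nv}{\mathrm{nv}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Ind}{Ind}
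\DeclareMathOperator{\len}{len}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Gal}{Gal}

\title{On the main conjectures attached to Dasgupta's factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p\ge5$ and let $F$ be a Hida family whose residual representation is absolutely irreducible and $p$-distinguished. Palvannan deduced, from four further hypotheses, the main conjectures for the $3$-variable Rankin--Selberg product of $F$ with its dual and for the $2$-variable adjoint of $F$, both twisted by a Dirichlet character. We prove both conjectures without these hypotheses. The tame level and the character are arbitrary, there is no big image assumption, and the equalities include the primes above $p$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Motivation: Results of Dasgupta and Palvannan}

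Fix $p\ge5$ and an isomorphism $\overline\Q_p\cong\mathbb C$. Let $\Q_\infty=\bigcup\Q_n$ be the cyclotomic $\Z_p$-extension, $\Gamma$ its Galois group and $\kappa$ the tautological character of $\Gamma$. Write $\chi_p$ and $\omega$ for the cyclotomic and Teichm\"uller characters.

Let $F\in R[[q]]$ be a primitive Hida family of tame level $N$. Here $R$ is a normal local domain, finite over $\OO[[x]]$, and $\OO$, with uniformizer $\varpi$, is the integral closure of $\Z_p$ in $R$. We keep the two standing assumptions of \cite{Pa}.
\begin{itemize}
\item[(IRR)] $\bar\rho_F$ is absolutely irreducible.
\item[($p$-Dis)] The two characters occurring in $\bar\rho_F|_{G_{\Q_p}}$ are distinct.
\end{itemize}
The lattice $L_F$ of $\rho_F$ contains a $G_{\Q_p}$-stable line $L_F^+$. We write $\delta_F$ for its character and $\epsilon_F$ for the unramified character of $L_F/L_F^+$. Let $T$ be the normalization of $R\widehat\otimes_\OO R$ (in \cite{Pa} this ring is taken to be normal). It has two structure maps $i_1,i_2$ and weight variables $x_1,x_2$. Put $A=T[[\Gamma]]$, and let $\pi:A\to R[[\Gamma]]$ be the diagonal map.

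Let $\chi$ be a Dirichlet character. Let $\Sigma$ be a finite set of places containing $\infty$, $p$, another finite prime, and the primes where $F$ or $\chi$ ramifies. Let $\Sigma_0$ be the set of its finite primes other than $p$. Three representations of $G_\Sigma$ occur.

\medskip\noindent\textbf{The 4-dimensional representation.} This is $L_{4,3}=\Hom(L_F\otimes_{i_1}A,L_F\otimes_{i_2}A)(\chi\kappa^{-1})$. The submodule $L_{4,3}^+$ consists of the maps with image in $L_F^+\otimes_{i_2}A$.

\medskip\noindent\textbf{The 3-dimensional representation.} This is $L_{3,2}=\Ad^0(L_F)\otimes R[[\Gamma]](\chi\kappa^{-1})$. The submodule $L_{3,2}^+$ consists of the strictly upper triangular matrices if $\chi$ is even, and of the upper triangular ones if $\chi$ is odd.

\medskip\noindent\textbf{The 1-dimensional representation.} This is $L_{1,2}=R[[\Gamma]](\chi\kappa^{-1})$, with $L_{1,2}^+=L_{1,2}$ if $\chi$ is even and $L_{1,2}^+=0$ if $\chi$ is odd.

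\medskip
Let $\theta_{4,3},\theta_{3,2},\theta_{1,2}$ be the primitive $p$-adic $L$-functions of \cite{Da}, the first two taken with \emph{canonical periods}. This means the following. The Hecke algebra is Gorenstein, so the coefficient of $F$ in an $R$-adic ordinary cusp form of tame level $N$ ranges over a principal fractional ideal $H^{-1}R$. We multiply the functions of \cite{Da}, whose periods are Petersson norms, by $i_2(H)$ and $H$ respectively.

For one of the three modules $X$, let $D=X\otimes B^\vee$, where $B$ is the coefficient ring and $\vee$ is Pontryagin duality. Put
\[
\Sel(X)=\ker\big(H^1(G_\Sigma,D)\to H^1(I_p,D/D^+)\big),\qquad \Loc(\ell,X)=H^1(I_\ell,D)^{\Frob_\ell=1}.
\]
The main conjecture for $X$, as formulated in \cite{Pa}, is
\begin{equation}\tag{MC}\label{MC}
\Div(\theta)+\sum_{\ell\in\Sigma_0}\Div\Loc(\ell,X)^\vee=\Div\Sel(X)^\vee-\Div H^0(G_\Sigma,D)^\vee.
\end{equation}
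It is known for $L_{1,2}$ by \cite{MW,W90}. Following \cite{Pa}, (AD-TOR) is the statement that $\Sel(L_{3,2})^\vee$ is torsion, (ES) is the inequality $\ge$ in \eqref{MC} for $L_{4,3}$, and (UR) is the inequality $\le$ for $L_{3,2}$.

\begin{old}[Dasgupta \cite{Da}]
$\pi(\theta_{4,3})=\theta_{3,2}\,\theta_{1,2}$.
\end{old}

\begin{old}[Palvannan \cite{Pa}]
Assume \textup{(AD-TOR)}, \textup{(ES)} and \textup{(UR)}. Then \eqref{MC} holds for $L_{3,2}$. If moreover the right side of \eqref{MC} for $L_{4,3}$ has finite order in the divisor class group of $A$, then \eqref{MC} holds for $L_{4,3}$.
\end{old}

\section*{Main results}

In the following theorems $F$ is any family satisfying (IRR) and ($p$-Dis), and $\chi$ is any Dirichlet character.

\begin{Theorem}\label{t1}
\textup{(AD-TOR)} holds. For $L_{4,3}$ and $L_{3,2}$, the right side of \eqref{MC} is a principal divisor.
\end{Theorem}

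\begin{Theorem}\label{t2}
The inequality \textup{(ES)} holds.
\end{Theorem}

\begin{Theorem}\label{t3}
The main conjecture \eqref{MC} holds for $L_{4,3}$ and for $L_{3,2}$.
\end{Theorem}

Theorem \ref{t3} is the main result. Theorem \ref{t1} follows quickly from \cite{Ne,NT,Gi}.

\section*{Relation to earlier work}

Kings, Loeffler and Zerbes \cite{KLZ} prove one divisibility for a fixed pair of forms, under a big image hypothesis. Loeffler and Zerbes \cite{LZ1} bound the Selmer group of a symmetric square with a non-quadratic twist, and Kundu, Ray and Vigni \cite{KRV} extend this to Hida families. These bounds require big image and contain an extra Kubota--Leopoldt factor. For the untwisted adjoint of one form, \cite{LZ2} gives one divisibility up to powers of $p$. Results towards (UR), under additional hypotheses, are due to Urban \cite{Ur}.

The residual representation of $L_{4,3}$ is always reducible, so the usual Euler system machinery does not apply. To prove Theorem \ref{t2} we deform in auxiliary tame directions whose Bockstein maps are generic. This technique is developed by Xu \cite{Xu}, who attributes it to Fan--Wan and to a 2026 manuscript of OpenAI. There it is used at the prime $(\varpi)$ of $\OO[[\Gamma]]$, for residually irreducible representations. We need it at all height one primes of $A$, and this is made possible by passing to Zariski closures. For CM families we use Rubin's theorem instead.

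Equality then comes from a class number argument. It uses congruences between base changes of $F$ and other Hilbert modular forms, an idea of Doi--Hida--Ishii \cite{DHI} pursued by Tilouine--Urban \cite{TU}. To compare periods we prove a simultaneous non-vanishing theorem modulo $p$; see \cite{AS,KS} for earlier results on a single form. The argument is carried out for families that are Steinberg at some prime, and is transferred to all families in the manner of \cite{EPW}.

\begin{Remark}
Theorem \ref{t3} shows that the factor $H$ cannot be omitted unless it is a unit. We do not treat $p\le3$, or families failing (IRR) or ($p$-Dis).
\end{Remark}

\subsubsection*{Outline}
Section \ref{s1} proves Theorem \ref{t1}. Sections \ref{s2} and \ref{s3} prove Theorem \ref{t2}. Sections \ref{s4} and \ref{s5} prove Theorem \ref{t3}, using Appendix \ref{app}.

\subsubsection*{Terminology}
The sign $\sim$ means equality up to a unit. A height one prime $P$ has valuation $v_P$ and residue field $k_P$. A height one prime of $B_0[[\Gamma]]$ is \emph{horizontal} if it meets $B_0$ in $0$, and \emph{vertical} otherwise. Frobenius elements are arithmetic. The $L$-functions $L^\Sigma$ omit the Euler factors at $\Sigma_0$. The \emph{depletion} $g^\Sigma$ of a form $g$ omits the Fourier coefficients whose index is not prime to $\Sigma_0$. We write $\bpi=3.14\ldots$.

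\section{Selmer complexes and Theorem \ref{t1}}\label{s1}

\subsection{Determinants}
Let $B$ be a complete Noetherian normal local domain with finite residue field of characteristic $p$. Let $X$ be a finite free $B$-module with an action of $G_\Sigma$ and a $G_{\Q_p}$-stable summand $X^+$. Assume that $X^+$ has the same rank as the invariants of complex conjugation. The complex
\[
C(X)=\Cone\big(\RG(G_\Sigma,X)\to\RG(\Q_p,X/X^+)\big)[-1]
\]
is perfect, has Euler characteristic zero, and commutes with base change \cite{Ne}. Since $\Sigma_0\neq\emptyset$, the map $H^2(G_\Sigma,X)\to H^2(\Q_p,X)$ is onto, so $H^3(C(X))=0$.

We call $X$ \emph{acyclic at} a prime if $C(X)$ becomes acyclic over its residue field, and \emph{torsion} if it is acyclic at $0$. The line $\det C(X)$ is free because $B$ is local. So a torsion $X$ has an invariant $\Delta(X)\in\Frac(B)^\times/B^\times$ with
\[
\Div\Delta(X)=\sum_i(-1)^i\Div H^i(C(X)).
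\]
It is multiplicative in exact sequences of pairs $(X,X^+)$. If $X$ is acyclic at the kernel of $\varphi:B\to B'$, then $X$ is torsion, $\Delta(X)$ is a unit at $\ker\varphi$, and $\varphi(\Delta(X))\sim\Delta(X\otimes B')$.

Now let $B=B_0[[\Gamma]]$ and $X=X_0\otimes\kappa^{\pm1}$. For $\ell\in\Sigma_0$ put
\[
e_\ell(X)=\det\big(1-\Frob_\ell\mid (X(-1)\otimes\Frac B)_{I_\ell}\big)\in B,\qquad
\Delta^\pr(X)=\Delta(X)\Big/\prod_{\ell\in\Sigma_0}e_\ell(X).
\]
Only horizontal primes divide $e_\ell(X)$. Adding a prime $\ell$ to $\Sigma$ multiplies $\Delta(X)$ by $e_\ell(X)$, so $\Delta^\pr(X)$ is independent of $\Sigma$. We give $X^*(1)$ the orthogonal filtration.

\begin{proposition}\label{det}
Suppose that $X$ is torsion. Then $X^*(1)$ is torsion and $\Delta^\pr(X^*(1))\sim\Delta^\pr(X)$. Moreover
\[
\Div\Loc(\ell,X)^\vee=\Div e_\ell(X),\qquad \Div\Sel(X)^\vee-\Div H^0(G_\Sigma,D)^\vee=\Div\Delta(X).
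\]
\end{proposition}

\begin{proof}
The module $H^2(\Q_\ell,X)=X(-1)_{G_{\Q_\ell}}$ is finite over $B_0$, and its divisor is that of $e_\ell(X)$. By local duality $H^1(\Q_\ell,X^*(1))$ has the same divisor. This last group is dual to $H^1(\Q_\ell,D)$, which equals $\Loc(\ell,X)$ by \cite[\S1.3]{Pa}.

By global duality, $\mathrm{RHom}(C(X),B)[-3]$ is the fibre of $C(X^*(1))\to\bigoplus_{\Sigma_0}\RG(\Q_\ell,X^*(1))$. So $X^*(1)$ is torsion, and $\Delta(X^*(1))\sim\Delta(X)\prod_\ell e_\ell(X^*(1))/e_\ell(X)$.

Let $C(D)$ be the analogous complex for $D$. Then $C(D)^\vee=\mathrm{RHom}(C(X),B)$, so $\Div\Delta(X)=\Div H^1(C(D))^\vee-\Div H^0(C(D))^\vee$. With $Z=H^0(I_p,D/D^+)$ there is an exact sequence
\[
0\to H^0(C(D))\to H^0(G_\Sigma,D)\to Z^{\Frob_p=1}\to H^1(C(D))\to\Sel(X)\to Z/(\Frob_p-1)Z\to H^2(C(D)).
\]
The dual of the last term is pseudo-null, because $H^3(C(X))=0$. The module $Z^\vee$ is finite over $B_0$, hence torsion, so the two terms involving $Z$ cancel.
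\end{proof}

Thus \eqref{MC} says that $\theta\sim\Delta^\pr(X)$. This statement, and either divisibility in it, is unaffected by enlarging $\Sigma$, or by enlarging $\OO$ and normalizing. We do both freely.

\subsection{Torsion}

\begin{lemma}\label{gil}
Let $K$ be imaginary quadratic with $p=\p\bar\p$ split, and let $\Gamma_K$ be the Galois group of its $\Z_p^2$-extension. Let $\psi$ be the tautological character of $\Gamma_K$ times a character of finite order. Let $X=\Ind_K^\Q\psi$ over $\OO[[\Gamma_K]]$, with $X^+$ the line belonging to $\p$. Then $X$ is acyclic at $(\varpi)$, and hence at $0$.
\end{lemma}

\begin{proof}
Let $K_\infty/K$ be the $\Z_p$-extension unramified outside $\p$. It suffices to show that $X$ becomes torsion over $(\OO/\varpi)[[\Gal(K_\infty/K)]]$. As the Euler characteristic is zero, we need the following: only finitely many classes in $H^1(K_\Sigma/K_\infty,\bar\psi)$ are trivial above $\bar\p$.

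Gillard \cite{Gi} proved that, for $K'/K$ finite abelian, the Galois group of the maximal abelian pro-$p$ extension of $K'K_\infty$ unramified outside $\p$ is finitely generated over $\Z_p$. The primes in $\Sigma_0$ are finitely decomposed in $K_\infty$, so they contribute a finite group. The finiteness follows.
\end{proof}

Let $\mathcal K$ be the set of arithmetic points of $R$ that come from newforms $f$ of level $N$ and weight $k\ge4$. If $F$ is not CM, neither is $f$. In that case Newton and Thorne \cite[Theorem B]{NT} proved that
\begin{equation}\label{NT}
H^1_f(E,\Ad^0V_f)=0\qquad\text{for every real abelian field }E.
\end{equation}
By purity, the Bloch--Kato condition is empty away from $p$. At $p$ it is the condition defining ordinary deformations.

\begin{proof}[Proof of Theorem \ref{t1}]
Let $F$ be non-CM and $\chi$ even. Specialize $L_{3,2}$ at a point of $\mathcal K$ and at a finite order character $\psi$ of $\Gamma$ such that $\chi\psi^{-1}$ is ramified at $p$. The $H^1$ of the resulting complex is a Bloch--Kato Selmer group, which vanishes by \eqref{NT}. Its $H^0$ and $H^3$ also vanish, so it is acyclic. Hence $L_{3,2}$ is torsion. Duality exchanges $\chi$ and $\omega\chi^{-1}$, which gives the odd case. If $F$ is CM, then $L_{3,2}$ is the sum of a module of type $L_{1,2}$ and a base change, along an injective map, of a module as in Lemma \ref{gil}. So it is again torsion.

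Write $L_\pi=L_{4,3}\otimes_\pi R[[\Gamma]]$. For $\chi$ even, the trace gives an exact sequence of pairs $0\to L_{3,2}\to L_\pi\to L_{1,2}\to0$. For $\chi$ odd, the scalars give one with the outer terms exchanged. So $L_\pi$ and $L_{4,3}$ are torsion, and
\begin{equation}\label{fact}
\pi(\Delta(L_{4,3}))\sim\Delta(L_{3,2})\Delta(L_{1,2}).
\end{equation}
Now apply Proposition \ref{det}.
\end{proof}

From now on $L=L_{4,3}$, we write $\theta^\Sigma=\theta\prod_\ell e_\ell$, and
\[
u_\chi=\theta_{4,3}/\Delta^\pr(L).
\]
Theorem \ref{t2} says that $u_\chi\in A$. The Euler factors commute with $\pi$ up to units \cite[\S6.3]{Pa}. So if $u_\chi\in A$, then \eqref{fact}, Dasgupta's theorem and \eqref{MC} for $L_{1,2}$ give
\begin{equation}\label{diag}
\theta_{3,2}\sim\pi(u_\chi)\,\Delta^\pr(L_{3,2}).
\end{equation}
Since $\pi$ is local, Theorem \ref{t3} will then follow once $\pi(u_\chi)$ is shown to be a unit.

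\section{Tame deformations of Beilinson--Flach classes}\label{s2}

\subsection{Review of the classes}
Let $X$ be $L$ or $L^*(1)$. A \emph{presentation} of $X$ is an isomorphism $X\cong V_1\otimes V_2\otimes\Xi$ with $V_j=L_{F\otimes\xi_j}\otimes_{i_j}A$. Here $\xi_j$ is a Dirichlet character with conductor supported in $\Sigma_0$, and $\Xi$ is a character unramified outside $p$. Then $X^+=V_1\otimes V_2^+\otimes\Xi$, and we put $X^b=X^++V_1^+\otimes V_2\otimes\Xi$.

Let $\theta^\nv\in A$ be Hida's imprimitive Rankin--Selberg function for this presentation, multiplied by the congruence element of $F\otimes\xi_2$ \cite{H1}, \cite[\S7.7]{KLZ}. Its Euler factor $e^\nv_\ell$ is defined like $e_\ell(X)$, but using $(V_1)_{I_\ell}\otimes(V_2)_{I_\ell}$. The associated primitive function is
\begin{equation}\label{prim}
\theta^\nv\prod_{\ell\in\Sigma_0}e_\ell^\nv/e_\ell(X).
\end{equation}
For $X=L$ and $\xi_2=1$ this is $\theta_{4,3}$, up to a unit. In particular
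\begin{equation}\label{vert}
v_P(\theta_{4,3})\ge0\qquad\text{for vertical }P.
\end{equation}

For $m$ squarefree and prime to $\Sigma$, and $c>1$ prime to $6m$ and $\Sigma$, there is a class ${}_cz_m\in H^1(\Q(\mu_m),X)$, unramified outside $\Sigma$ and $m$. These classes have the following properties \cite[5.2.3, 8.1.3--8.1.7, \S8.2, 10.1.1, 10.2.2]{KLZ}.
\begin{itemize}
\item[(B1)] The corestriction of ${}_cz_m$ to $\Q$ is $\prod_{q\mid m}t_q\cdot{}_cz_1$, where $t_q$ is congruent modulo $q-1$ to a unit times $\det(1-\Frob_q\mid X)$.
\item[(B2)] The image of ${}_cz_m$ in $H^1(\Q(\mu_m)\otimes\Q_p,X/X^b)$ is zero.
\item[(B3)] Put $\mathfrak c_c=c^2(1-\vartheta(c)[c]^2)\in A[(\Z/m)^\times]$, where $\vartheta$ is a certain continuous character of $\prod_{\ell\in\Sigma}\Z_\ell^\times$ of infinite order. Then $\mathfrak c_d\cdot{}_cz_m=\mathfrak c_c\cdot{}_dz_m$.
\item[(B4)] There is an $A$-linear map $H^1(\Q_p,X^b/X^+)\to A$ that sends the localization of ${}_cz_1$ to $\mathfrak c_c\theta^\nv$.
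\end{itemize}

Let $\mathcal N\subset G_\Sigma$ be the subgroup fixing $\mu_{p^\infty}$ and all $p$-power roots of the primes in $\Sigma$. Call a height one prime $P$ of $A$ \emph{admissible} if
\begin{itemize}
\item $L\otimes k_P$ is absolutely irreducible and not isomorphic to $L^*(1)\otimes k_P$, and
\item the Zariski closure of the image of $\mathcal N$ in $\mathrm{GL}(L\otimes k_P)$ contains $-1$.
\end{itemize}

\begin{proposition}\label{bound}
If $P$ is admissible, then $v_P(\theta^\nv)\ge v_P(\Delta^\pr(L))$ for every presentation of $L$ or $L^*(1)$.
\end{proposition}

The rest of this section proves this. Write $\bar X=X\otimes k_P$. Cohomology with coefficients in $\bar X$ means that of $X/P$, tensored with $k_P$.

\subsection{The balanced complex}
No constituent of $\bar X|_{G_{\Q_p}}$ is $1$ or $\chi_p$. Otherwise, restricting to inertia would show that $P$ is horizontal. Restricting to $G_{\Q_p(\mu_{p^\infty})}$ would then make some $i_1(a_p(F))^{\pm1}i_2(a_p(F))^{\pm1}$ a root of unity in $T$. This is impossible, since $a_p(F)$ is not constant.

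For $\ell\in\Sigma_0$, choose a complex $U_\ell$ of finite free $A$-modules in degrees $1$ and $2$ with injective differential, and a map $\RG(\Q_\ell,X)\to U_\ell$ that is an isomorphism on $H^2$ at $P$. Such a map exists over the discrete valuation ring $A_P$, and one clears denominators. Put
\[
C^b=\Cone\Big(\RG(G_\Sigma,X)\to\RG(\Q_p,X/X^b)\oplus\bigoplus_\ell U_\ell\Big)[-1],
\]
and define $C^+$ in the same way using $X^+$. Over $k_P$ both have cohomology only in degrees $1$ and $2$. Since $X$ is torsion, $H^1(C^+)_P=0$ and $\len H^2(C^+)_P=v_P(\Delta^\pr(L))$. Also $\RG(\Q_p,X^b/X^+)_P\simeq A_P[-1]$. So we have an exact sequence
\[
0\to H^1(C^b)_P\to A_P\to H^2(C^+)_P\to H^2(C^b)_P\to0.
\]
Fix $c$ with $\vartheta(c)\ne1$. By (B4), it suffices to prove
\begin{equation}\label{goal}
{}_cz_1\in\mathfrak c_c\cdot\mathrm{Fitt}\big(H^2(C^b)_P\big)\cdot H^1(C^b)_P.
\end{equation}

The space $H^1(C^b\otimes k_P)$ embeds in $H^1(G_\Sigma,\bar X)$, and $H^2(C^b\otimes k_P)$ is a quotient of $H^2_c(G_\Sigma,\bar X)$. So the dual of $H^2(C^b\otimes k_P)$ embeds in $H^1(G_\Sigma,\bar X^*(1))$. Choose cocycles $x_0,\dots,x_h$ and $y_1,\dots,y_h$ giving bases of these two subspaces. They are orthogonal at each place of $\Sigma$, and $H^2(G_\Sigma,k_P(1))$ embeds in the sum of the local groups. Hence $x_a\cup y_b=dt_{ab}$ for some $1$-cochains $t_{ab}$. For $\sigma\in\mathcal N$ with $\sigma-1$ invertible on $\bar X$, define
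\[
M_\sigma=\Big(t_{ab}(\sigma)+\big\langle x_a(\sigma),\,\sigma(\sigma-1)^{-1}y_b(\sigma)\big\rangle\Big)_{a,b}.
\]

\begin{lemma}\label{span}
Such $\sigma$ exist, and the $M_\sigma$ span the space of all $(h+1)\times h$ matrices over $k_P$.
\end{lemma}

\begin{proof}
Existence follows from the condition on $-1$. The character $\chi_p$, the action on $\bar X$, and the functions $x_a,y_b,t_{ab}$ together define a block triangular representation of $G_\Sigma$. Let $\mathbf G\supset\mathbf N$ be the $\bar k_P$-points of the Zariski closures of $G_\Sigma\supset\mathcal N$. All these functions, and the identities between them, extend to $\mathbf G$. Let $\mathbf N_0$ be the kernel of $\mathbf N$ on $\bar X$. We extend scalars to $\bar k_P$.

We claim that the vectors $((x_a(g))_a,(y_b(g))_b)$, for $g\in\mathbf N_0$, span $\bar X^{h+1}\oplus\bar X^*(1)^h$. Their span is $\mathbf G$-stable, and the two constituents are irreducible and non-isomorphic. So if the claim fails, a non-trivial combination of the $x_a$, or of the $y_b$, vanishes on $\mathbf N_0$. It is then a cocycle on $\mathbf G/\mathbf N_0$. This group has a central element acting by $-1$, so the cocycle is a coboundary. This contradicts the choice of bases.

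For $g,g'\in\mathbf N_0$, the functions $x_a$ and $y_b$ vanish on $[g,g']$. Hence, for $\sigma\in\mathbf N$,
\[
M_{\sigma[g,g']}-M_\sigma=\big(t_{ab}([g,g'])\big)_{a,b}=\big(\langle x_a(g'),y_b(g)\rangle-\langle x_a(g),y_b(g')\rangle\big)_{a,b}.
\]
By the claim and bilinearity, these differences span all matrices. A linear relation satisfied by $M_\sigma$ for all $\sigma\in\mathcal N$ persists on $\mathbf N$, so it is trivial.
\end{proof}

\subsection{Proof of Proposition \ref{bound}}
Choose $\sigma_1,\dots,\sigma_r$, with $r\ge1$, whose matrices span. By Chebotarev's theorem, for each $n$ we can choose distinct primes $q_{i,n}\nmid 6c$ outside $\Sigma$ such that
\begin{itemize}
\item $\Frob_{q_{i,n}}\to\sigma_i$ in $G_\Sigma$ as $n\to\infty$;
\item $q_{i,n}\equiv1\bmod p^n$, and each prime in $\Sigma$ is a $p^n$-th power modulo $q_{i,n}$.
\end{itemize}
Let $\lambda_{i,n}:G_\Q\twoheadrightarrow\Z/p^n$ have conductor $q_{i,n}$. Fix a basis of $\Z_p(1)$, and normalize $\lambda_{i,n}$ so that $\mathrm{inv}_{q_{i,n}}(\lambda_{i,n}\cup t)=t(\Frob)$ for unramified classes $t$ with values in $\mu_{p^n}$.

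\emph{Patching.} Put $B=A[[Y_1,\dots,Y_r]]$ and $B_n=B/((1+Y_i)^{p^n}-1)_i$. Twist $X\otimes B_n$ by $\prod_i(1+Y_i)^{\lambda_{i,n}}$. The twist is trivial on the decomposition groups at $\Sigma$. So the recipe for $C^b$, with no condition at the $q_{i,n}$, gives a perfect complex $C_n$ over $B_n$. The cone of $C^b\to C_n\otimes A$ is the sum of the complexes $\Frob_{q_{i,n}}-1:X(-1)\to X(-1)$, in degrees $1$ and $2$. In particular the minimal models of the $C_n$ have bounded rank.

By compactness, we may pass to a subsequence along which the matrices describing these complexes and maps converge. We obtain a perfect complex $C_\infty$ over $B$ and a map $C^b\to C_\infty\otimes A$. This map is a quasi-isomorphism at $P$, because $\det(\sigma_i-1)\notin P$.

The localization $S$ of $B$ at $(P,Y_1,\dots,Y_r)$ is regular. Over $S$, the complex $C_\infty$ has a minimal model $\mathbf M:S^{h+1}\to S^h$.

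\emph{The linear part of $\mathbf M$.} We claim that the coefficient of $Y_i$ in $\mathbf M\bmod P$ is $\pm M_{\sigma_i}$. This coefficient is the Bockstein map. We may scale $x=x_a$, $y=y_b$ and $t=t_{ab}$ so that they and the vectors $\eta_j=(\sigma_j-1)^{-1}y(\sigma_j)$ are defined over $A/P$. We then compute modulo an arbitrary open ideal, at a large level $n$.

Put $\lambda=\lambda_{i,n}$. The twist adds $Y_i\lambda\cup(\cdot)$ to the global differential, to first order, and does not change the local terms. So the Bockstein of $x$ is represented by $\lambda\cup x$, with zero components at $\Sigma$. To pair it with $y$, we trivialize $y$ at $q_{j,n}$ by $\eta_j$. Since $\lambda\cup x\cup y=-d(\lambda\cup t)$, the pairing equals
\[
\pm\sum_j\mathrm{inv}_{q_{j,n}}\big(\lambda\cup(t+x\cup\eta_j)\big).
\]
Each $t+x\cup\eta_j$ is an unramified local cocycle. So only $j=i$ contributes, and it contributes the value of this cocycle at Frobenius. This proves the claim.

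The entries of $\mathbf M$ are therefore part of a regular system of parameters of $S$. The initial forms of its maximal minors are the maximal minors of a generic matrix, so these minors have no common factor. As $S$ is factorial, $\ker\mathbf M$ is generated by the vector $\mathbf m$ of signed maximal minors.

\emph{The classes.} Put $m_n=\prod_iq_{i,n}$. Choose integers $d_n>1$ prime to $6m_n$ that tend to $1$ in $\prod_{\ell\in\Sigma}\Z_\ell^\times$ and satisfy $\lambda_{1,n}(d_n)=1$ and $\lambda_{i,n}(d_n)=0$ for $i>1$. By Shapiro's lemma and (B2), ${}_cz_{m_n}$ and ${}_{d_n}z_{m_n}$ define classes in the analogue of $C_n$ without the terms $U_\ell$. Include these complexes and classes in the patching. Since $H^0$ and $H^1$ of $U_\ell\otimes B$ vanish, the limits lie in $H^1(C_\infty)$. Write them as $w\mathbf m$ and $w'\mathbf m$, with $w,w'\in S$.

The limit of $\mathfrak c_{d_n}$ is a unit times $Y_1$. The limit $\mathfrak c$ of $\mathfrak c_c$ is non-zero at $Y=0$, so it is prime to $Y_1$. By (B3), $\mathfrak c$ divides $Y_1w$, and hence divides $w$. Now set $Y=0$. By (B1), $w\mathbf m$ becomes a unit multiple of ${}_cz_1$. The vector $\mathbf m(0)$ generates $\mathrm{Fitt}(H^2(C^b)_P)\cdot H^1(C^b)_P$. This proves \eqref{goal}. \qed

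\section{Theorem \ref{t2}}\label{s3}

We must show that $v_P(u_\chi)\ge0$ for every height one prime $P$. By \eqref{vert}, this holds if $P$ is vertical and $L$ is acyclic at $P$.

\subsection{The primes that are not admissible}

\begin{lemma}\label{class}
Suppose that $F$ is not CM. Every height one prime of $A$ is either admissible, or is a vertical prime at which $L$ is acyclic.
\end{lemma}

\begin{proof}
Let $\rho_j$ be $i_j\circ\rho_F$ modulo $P$. It is absolutely irreducible by (IRR). If $P\cap i_j(R)=0$, its projective image is Zariski dense, since $F$ is not CM. Let $\mathbf H\subset\mathrm{PGL}_2\times\mathrm{PGL}_2$ be the Zariski closure of the joint projective image.

Suppose that $\mathbf H$ contains one of the two factors. Then $L\otimes k_P$ is absolutely irreducible. Since $G_\Sigma/\mathcal N$ is solvable, the closure of $\mathcal N$ contains the corresponding $\mathrm{SL}_2$, and so contains $-1$. If $P$ is vertical, the determinants of $L$ and $L^*(1)$ differ modulo $P$, so $P$ is admissible.

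\emph{Case 1: $P$ is horizontal.} The characters $i_j\circ\delta_F|_{I_p}$ are multiplicatively independent, so $\mathbf H$ contains a maximal torus. Hence $\mathbf H=\mathrm{PGL}_2\times\mathrm{PGL}_2$, and $L\otimes k_P$ has no non-trivial self-twist. As $L^*(1)$ is the twist of $L$ by an odd character, $P$ is admissible.

\emph{Case 2: $P$ is vertical and $p\notin P$.} One of the $i_j$ remains injective modulo $P$. By Goursat's lemma, either $\mathbf H$ contains a factor, or $\rho_1\cong\rho_2\otimes\eta$ for a character $\eta$. In the second case, comparing inertia at $p$ shows that $i_2$ is injective modulo $P$. Write $\eta$ as a Dirichlet character $\eta_0$ times a character of $\Gamma$. After a finite extension, $L/P$ is the base change of $L_\pi$, formed with $\chi\eta_0^{-1}$, along an injective map. It is therefore torsion, by the proof of Theorem \ref{t1}.

\emph{Case 3: $p\in P$.} The variables $x_1,x_2$ remain independent, so $\mathbf H$ again contains a maximal torus. Its identity component is then a product of two groups, each a torus or $\mathrm{PGL}_2$. We may assume that both are tori, so $\rho_j=\Ind_{K_j}^\Q\varphi_j$ for quadratic fields $K_j$. The projective image is infinite, so $K_j$ is imaginary. The group $G_{\Q_p}$ acts reducibly with infinite projective image, so $p$ splits in $K_j$. By ($p$-Dis), $\bar\rho_F(G_{\Q_p})$ lies in only one maximal torus, so $K_1=K_2=K$.

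Choose $\varphi_2$ to restrict to $i_2\circ\delta_F$ at $\p$. Then $L/P$ is the sum of the inductions of
\begin{equation}\label{ind}
\varphi_2\varphi_1^{-1}\chi\kappa^{-1}\qquad\text{and}\qquad\varphi_2(\varphi_1^c)^{-1}\chi\kappa^{-1},
\end{equation}
filtered as in Lemma \ref{gil}. Both characters have infinite order on the anticyclotomic part of $\Gamma_K$, and $\kappa$ is a free variable. So the corresponding maps out of $\OO[[\Gamma_K]]$ have kernel $(\varpi)$, and Lemma \ref{gil} applies.
\end{proof}

\subsection{Issues related to primitivity}
Let $F$ be non-CM. By Lemma \ref{class} and Proposition \ref{bound}, we have $v_P(u_\chi)\ge0$ unless $P$ divides some $e_\ell(L)$. So let $P$ be horizontal.

For any presentation of $L$ or $L^*(1)$, the function \eqref{prim} lies in $\Frac(T)^\times A^\times\theta_{4,3}$. Indeed, two presentations of the same module interpolate the same $L$-values, with periods that depend only on the weights. The passage from $L$ to $L^*(1)$ is the functional equation \cite{CH}. It therefore suffices to find a presentation with $v_P(e_\ell^\nv)=v_P(e_\ell(X))$ for all $\ell$.

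Let $\Theta_X=\det V_1\det V_2\cdot\Xi^2\bmod P$. It does not depend on the presentation, and $\Theta_L\Theta_{L^*(1)}=\chi_p^2$. Since $k_P$ has characteristic zero, we can choose $X$ so that neither $\Theta_X\chi_p^{-2}$ nor $\Theta_X\chi_p^{-4}$ has finite order. As $G_{\Q_\ell}$ has open image in $\Gamma$, the restriction of $\Theta_X$ to $G_{\Q_\ell}$ is then neither $\chi_p^2$ nor $\chi_p^4$.

Suppose that $P$ divides $e_\ell(X)$. Write $\bar X(-1)=W_1\otimes W_2$, where $W_1=V_1\otimes k_P$. There is a non-zero $G_{\Q_\ell}$-invariant bilinear form on $W_1\times W_2$. It has rank one, since otherwise $\Theta_X=\chi_p^2$ on $G_{\Q_\ell}$. So $W_j$ has a quotient character $\mu_j$, with $\mu_1\mu_2=1$. Let $\mu_j'$ be the other constituent of $W_j$.

If $F$ were special at $\ell$, we would have $\mu_j'=\mu_j\chi_p$, giving $\Theta_X=\chi_p^4$. So $I_\ell$ acts through a finite group. Also $\mu_1'\mu_2'\ne1$. Since $T\to k_P$ is injective, $\mu_1=\mu_1'$ if and only if $\mu_2=\mu_2'$, and so neither holds. Thus $\mu_1\mu_2$ is the only trivial constituent of $\bar X(-1)$.

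Replace $(\xi_1,\xi_2)$ by $(\xi_1\xi,\xi_2\xi^{-1})$, where $\xi$ has $\ell$-power conductor and makes $\mu_1$ and $\mu_2$ unramified. The trivial constituent now contributes to $e_\ell^\nv$, so $e_\ell(X)/e_\ell^\nv$ is a unit at $P$. Doing this for each $\ell$ proves Theorem \ref{t2} for non-CM families.

\subsection{CM families}
If $F$ has CM by $K$, then $L$ itself is the sum of the inductions of two characters as in \eqref{ind}. The two-variable main conjecture for $K$ says that $\Delta^\pr(L)$ is, up to a unit, the product of their Katz $p$-adic $L$-functions. This is Rubin's theorem \cite{Ru}; see \cite{JLK} for arbitrary characters and \cite{dS} for the passage to $p$-adic $L$-functions. By the factorization formula of Hida and Tilouine \cite[Theorem 8.1]{HT}, $\theta_{4,3}$ is, up to a unit, the same product times a meromorphic function of the dominant weight variable alone. Hence $v_P(u_\chi)=0$ unless $P\cap i_2(R)\ne0$.

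If $P\cap i_2(R)\ne0$, then $P$ is vertical, and $x_1$ and $\kappa$ remain free variables modulo $P$. So does $x_2$ if $p\in P$. The two maps $\OO[[\Gamma_K]]\to A/P$ therefore have kernel $0$ or $(\varpi)$. By Lemma \ref{gil}, $L$ is acyclic at $P$. This completes the proof of Theorem \ref{t2}. \qed

\section{Congruences in the cyclotomic tower}\label{s4}

\begin{proposition}\label{stein}
If $F$ is Steinberg at some prime $\ell\ne p$, then $u_\chi$ is a unit for every $\chi$.
\end{proposition}

The functional equation of $\theta_{3,2}$ exchanges $\chi$ and $\omega\chi^{-1}$, and its $\varepsilon$-factor is a unit \cite[\S10]{Da}. By Proposition \ref{det} and \eqref{diag}, we may thus assume that $\chi$ is even. After twisting by a character of $\Gamma$, we may also assume that $\chi$ is at most tamely ramified at $p$. We add $2$ to $\Sigma$.

Let $E_0$ be the real field cut out by $\chi$, and put $E_n=E_0\Q_n$. Then $E_n/E_0$ is totally ramified above $p$. The characters of $\Gal(E_n/\Q)$ are the $\xi\psi^{-1}$, where $\xi\in\langle\chi\rangle$ and $\psi$ is a character of $\Gamma/\Gamma^{p^n}$. Let $\theta_\xi$ and $\Delta_\xi$ denote $\theta^\Sigma_{3,2}$ and $\Delta(L_{3,2})$ for the character $\xi$. Put
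\[
\Theta_n=\prod_{\xi,\ \psi\ne1}\psi(\theta_\xi),\qquad \Delta_n=\prod_{\xi,\ \psi\ne1}\psi(\Delta_\xi).
\]
Omitting $\psi=1$ avoids the trivial zeros. For sequences of divisors of $R$, write $\mathcal D_n\preceq\mathcal D_n'$ if $\mathcal D_n-\mathcal D_n'$ is bounded above by a fixed divisor. We shall prove that $\Div\Theta_n\preceq\Div\Delta_n$.

\subsection{Ordinary deformations}
Let $C_n$ be the complex $C(\Ad^0L_F)$ formed over $E_n$, with the strictly upper triangular condition at $v\mid p$. Let $C'_n$ be the variant in which cochains at $v\mid p$ are upper triangular with unramified diagonal part. There is an exact triangle
\[
C_n\to C_n'\to\bigoplus_{v\mid p}\RG(G_v/I_v,R).
\]
The family $F$ is not CM, so \eqref{NT} shows that $C_n'$ is generically acyclic. Restriction from $E_0$ to $E_n$ is an isomorphism on the third term. Hence the cone of $C_0'\to C_n'$ is the cone of $C_0\to C_n$. By Shapiro's lemma, after extending scalars this cone is a successive extension of the complexes $C(\Ad^0L_F\otimes\xi\psi^{-1})$ with $\psi\ne1$. So $\Delta_n$ is defined and non-zero, and it is the determinant of this cone.

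We have $H^0(C_n')=H^3(C_n')=0$. For a height one prime $\q$ of $R$, put $J_\q=\Frac(R)/R_\q$. Then $H^1(C_n')_\q$ embeds in $H^0(E_0\Q_\infty,\Ad^0L_F\otimes J_\q)$, which is killed by a non-zero element of $R$ independent of $\q$. Also $H^2(C_n')_\q\cong H^1(C_n'\otimes J_\q)$. Therefore
\begin{equation}\label{step1}
\mathcal S_n:=\sum_\q\len H^1(C_n'\otimes J_\q)\cdot\q\ \preceq\ \Div\Delta_n.
\end{equation}

\subsection{Interpolation formulas}
For functions on $\mathcal K$, write $g\approx g'$ if some positive power of $g/g'$ is the value of a unit of a finite extension of $R$, times a factor that tends $p$-adically to $1$ as $k\to+\infty$. Every point of $\mathcal K$ is a $p$-adic limit of points with $k\to+\infty$. So an element of $\Frac(R)$ that is $\approx1$ is a unit.

Let $\psi\ne1$ have conductor $p^r$. The Gauss sums of conductor $p^r$ are roots of unity times $p^{r/2}$, because $r\ge2$. The interpolation formula for the symmetric square (\cite{Da}, \cite[\S2.3]{LZ1}) gives
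\begin{equation}\label{int1}
\psi(\theta_\xi)\approx H\,p^{rk}\,\frac{\Gamma(k)\,L^\Sigma(1,\Ad^0f\otimes\xi\psi^{-1})}{\bpi^{k+1}\langle f,f\rangle}.
\end{equation}
Here $\langle f,f\rangle$ is the Petersson integral over $\Gamma_1(N)$.

Let $\nu_1$ be an even and $\nu_2$ an odd character of $2$-power conductor. Hida's construction \cite[Theorem 5.1]{H1}, applied to $F$ and a depleted Eisenstein series of weight one, gives $\mathcal L_{\xi,\psi}\in R[\psi]$ with
\begin{equation}\label{int2}
\mathcal L_{\xi,\psi}\approx H\,p^{r(2k-3)}\,\frac{\Gamma(k-1)^2\prod_{j=1,2}L^\Sigma(k-1,f\otimes\nu_j\xi\psi^{-1})}{\bpi^{2k-2}\langle f,f\rangle}.
\end{equation}

\begin{lemma}\label{unit}
For infinitely many $m$, the following holds. If the conductor of each $\nu_j$ is $2^m$ for one of these $m$, then all $\mathcal L_{\xi,\psi}$ are units.
\end{lemma}

\begin{proof}
It suffices to check this at one $f\in\mathcal K$ of large weight. The two sign components of the localized cohomology $H^1(\Gamma_1(N),\mathrm{Sym}^{k-2}\OO^2)$ are free of rank one over the Hecke algebra, and they are in perfect duality \cite[\S3]{EPW}, \cite{H2}. So the integral periods $\Omega^\pm$ of $f(z)(zX+Y)^{k-2}dz$ satisfy $\Omega^+\Omega^-\sim\langle f,f\rangle/H(f)$.

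Let $\phi^\pm(x)$ be the even and odd parts of $\int_x^{i\infty}g\,dz$, divided by $\Omega^\pm$ and reduced modulo $\varpi$, where $g$ is the ordinary $p$-stabilization of $f^\Sigma$. The normalized modular symbols of $f^\Sigma$ are non-zero modulo $\varpi$ by Ihara's lemma \cite[\S\S3.6--3.8]{EPW}. An ordinary symbol modulo $\varpi$ is determined by its zeroth moment, so $\phi^\pm\ne0$. These functions are non-degenerate symbols in the sense of Appendix \ref{app}. Indeed, a function on the cusps of a congruence subgroup has Eisenstein eigenvalues, which (IRR) excludes.

Let $\phi_\xi^\pm$ be their twists by the prime-to-$p$ part of $\xi$. Twisting is an integral combination of translations and is invertible on depleted forms. So the $\phi_\xi^\pm$ are non-degenerate. They are $U_p$-eigenvectors with non-zero eigenvalue, so $\sum_{a\bmod p}\phi_\xi^\pm(x+a/p)$ is non-degenerate. The norm element of $\overline\F_p[\Z/p]$ is a multiple of every non-zero element. Hence each
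\[
\phi_{\xi,i}^\pm(x)=\sum_{a\in\F_p^\times}a^i\,\phi_\xi^\pm(x+a/p)
\]
is non-degenerate. Each is even or odd, and each changes sign under $x\mapsto x+\frac12$, because $2\in\Sigma_0$.

By \cite[Chapter I]{MTT}, the right side of \eqref{int2} is a unit times the product of two integrals. They are the integrals of $x^{k-2}$, times a finite order character, against the $\OO$-valued measures on $\Z_p^\times$ attached to the two twists of $g$. Modulo the maximal ideal, $\psi$ is trivial. So the $j$-th integral reduces to a unit times $\sum_b\nu_j^{-1}(b)\phi^\pm_{\xi,i}(b/2^m)$, for some $i$ and for the sign giving the parity of $\nu_j$. Now apply Proposition \ref{simul}.
\end{proof}

Let $\varepsilon$ be the tame character of $F$. We choose $\nu_1,\nu_2$ as in the lemma, with distinct large conductors. Put $\varsigma=\varepsilon\nu_1\nu_2$. Then every $\varsigma\xi$ is ramified at $2$.

\subsection{A Rankin--Selberg integral}
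Fix $n$, and let $E=E_n$ have degree $d$, discriminant $D$ and different $\mathfrak d$. We view Dirichlet characters as characters of $E$ through the norm. Expand a holomorphic form on $\mathrm{GL}_2(\mathbb A_E)$ of parallel weight $w$ as
\[
G\begin{pmatrix}y&x\\0&1\end{pmatrix}=|y|^{w/2}\Big(a_0(y)+\sum_{t\gg0}a(ty\mathfrak d,G)\,e^{-2\bpi\mathrm{Tr}(ty_\infty)}\mathbf e(tx)\Big).
\]
Put $a_1(G)=a(\OO_E,G)$. Products and Hecke operators preserve $p$-integrality of the coefficients.

For $f\in\mathcal K$, let $f_E$ be its base change to $E$ and let $\phi$ be the depletion of $f_E$. Let $G_1$ be the depletion of the weight one Eisenstein series with characters $\varepsilon\nu_1,\varepsilon\nu_2$. Choose a common level $\n$ for $\phi$ and $G_1$, independent of $k$ and divisible by exactly the primes above $\Sigma_0$.

Let $\mathcal E(\varsigma,s,w)$ be the Eisenstein series attached to the following section. At infinity it has weight $w$ and value $1$ at the identity. At a finite place it is
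\[
g\mapsto|\det g|^s\int_{E_v^\times}\Phi_v((0,t)g)\,\varsigma(t)|t|^{2s}\,d^\times t,\qquad \mathrm{vol}(\OO_v^\times)=1.
\]
Here $\Phi_v=1_{\OO_v^2}$ for $v\nmid\n$, and $\Phi_v(x,y)=1_{\n_v}(x)1_{\OO_v^\times}(y)\varsigma^{-1}(y)$ for $v\mid\n$. With $w=k-1$, put
\[
G_2=D^{w-1/2}\Big(\frac{\Gamma(w)}{(-2\bpi i)^w}\Big)^d\mathcal E(\varsigma,w/2,w).
\]
Its non-constant coefficients are the products of the local sums
\[
N\mathfrak d_v^{\,w-1/2}\int\widehat\Phi_v(ty,t^{-1})\,\varsigma(t)|t|^{w-1}d^\times t,
\]
where $\widehat\Phi_v$ is the Fourier transform in the second variable. These sums are $p$-integral. By the functional equation, the constant term is a unit times $L_E(1-w,\varsigma^{-1})$ times Euler factors at $\Sigma_0$. It is $p$-integral, because each Dirichlet character occurring in it is ramified at $2$. The same formulas show that the ordinary $p$-stabilizations of the $G_2$ form an integral Iwasawa family $\mathcal G_2$, whose member of weight $w$ is congruent to $G_2$ modulo $p^{w-1}$.

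\begin{lemma}\label{RS}
Let $b_n(f)$ be the coefficient $a_1$ of the $f_E$-isotypic part of $G_1G_2$. Then
\[
b_n(f)\approx D^{k-3}\Big(\frac{\Gamma(k-1)^2}{\bpi^{k-3}\Gamma(k)}\Big)^d\,\frac{\prod_{j=1,2}L^\Sigma(k-1,f_E\otimes\nu_j)}{L^\Sigma(1,\Ad^0f_E)}.
\]
\end{lemma}

\begin{proof}
At $v\mid\n$, the Kirillov function of $\phi$ is supported on one coset of $\OO_v^\times$. The invariant inner product is the $L^2$ product in the Kirillov model. Hence $b_n(f)=\langle G_1G_2,\phi\rangle/\langle\phi,\phi\rangle$.

Let $\mathsf c$ be the constant that comes from the Haar measure and the volume of $K_0(\n)$. Up to powers of $2$, unfolding gives
\begin{align*}
\langle G_1\mathcal E(\varsigma,w/2,w),\phi\rangle&=\mathsf c\,D^{k-1}\Big(\frac{\Gamma(k-1)}{(4\bpi)^{k-1}}\Big)^d\prod_jL^\Sigma(k-1,f_E\otimes\nu_j),\\
\langle\phi\,\mathcal E(1,s,0),\phi\rangle&=\mathsf c\,D^{s+k-1}\Big(\frac{\Gamma(s+k-1)}{(4\bpi)^{s+k-1}}\Big)^d\zeta_E^\Sigma(s)L^\Sigma(s,\Ad^0f_E).
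\end{align*}
The intertwined part of the constant term of $\mathcal E(1,s,0)$, at the identity, is
\[
D^{-1/2}N\n^{1-2s}\zeta_E(2s-1)\prod_{v\mid\n}(1-Nv^{-1})\cdot\Big(\int_{\mathbb R}(1+x^2)^{-s}dx\Big)^d.
\]
So the residue of $\mathcal E(1,s,0)$ at $s=1$ is $\frac12\bpi^dD^{-1/2}N\n^{-1}\mathrm{Res}_{s=1}\zeta_E^\Sigma$. Hence
\[
\langle\phi,\phi\rangle=2\mathsf c\,N\n\,D^{k+1/2}\Big(\frac{\Gamma(k)}{\bpi(4\bpi)^k}\Big)^dL^\Sigma(1,\Ad^0f_E).
\]
Dividing, and inserting the normalization of $G_2$, gives the lemma.
\end{proof}

Let $\TT$ be the $R$-algebra generated by the $T_v$, for $v$ outside $\Sigma$, and the $U_v$, for $v\mid p$. It acts on the ordinary $R$-adic Hilbert modular forms of parallel weight and tame level $\n$ whose central character is that of $F$. By \cite{W88}, $\TT$ is reduced, finite and torsion-free, and every classical ordinary eigensystem of this level and character factors through it. Its components carry Galois representations with determinant $\det\rho_F$. At $v\mid p$ these have an unramified quotient $\epsilon_v$, with $\epsilon_v(\Frob_v)=U_v$.

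Base change of $F$ gives $\lambda:\TT\to R$. Let $I$ be its kernel. Let $b_n$ be the coefficient $a_1$ of the $\lambda$-part of the ordinary projection $\mathcal G$ of $G_1\mathcal G_2$. It lies in $\Frac(R)$, after an unramified extension of $\OO$ that does not affect divisors. For $t\in\mathrm{Ann}(I)$,
\begin{equation}\label{ann}
\lambda(t)b_n=a_1(t\mathcal G)\quad\text{is integral.}
\end{equation}
In weight $k$, the operators $T_v$ and $U_v$ agree modulo $p^{k-1}$ on Fourier expansions. So the value of \eqref{ann} at $f$ is congruent to $\lambda(t)(f)\,b_n(f)$ modulo $p^{k-2}$. Thus, along a sequence with $k\to+\infty$ that converges to a point where $\lambda(t)\ne0$, the numbers $b_n(f)$ tend to the value of $b_n$.

Combine Lemma \ref{RS} for $E_n$ and $E_0$ with \eqref{int1}, \eqref{int2}, Lemma \ref{unit} and the conductor--discriminant formula. This gives $b_n(f)\Theta_n\approx b_0(f)$, and in the limit
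\begin{equation}\label{step2}
b_n\Theta_n\sim b_0.
\end{equation}
We also need $b_0\ne0$. Fix $f\in\mathcal K$. The value of $b_0$ at $f$ is the integral of Lemma \ref{RS} with $G_2$ replaced by its $p$-stabilization, followed by ordinary projection. This multiplies $b_0(f)$ by the usual Euler factors at $v\mid p$. They are quotients of terms $1-z$ in which $z$ is a unit times $\beta_v$ or $\beta_v/Nv$, where $\beta_v$ is the non-unit Hecke root of $f_E$. These terms are units, since $k\ge4$. Finally $b_0(f)\ne0$, because the Euler products in its numerator converge absolutely.

\subsection{Congruences give Selmer classes}

\begin{lemma}\label{step3}
We have $-\Div b_n\preceq\mathcal S_n$.
\end{lemma}

\begin{proof}
Let $\q$ be a height one prime of $R$, and put $J=J_\q$. The representation $\rho_F\bmod\q$ has infinite projective image. This is seen on $I_p$ if $p\in\q$, and on a Frobenius element at the Steinberg prime otherwise. So it is not induced from a real quadratic field. As it is odd and absolutely irreducible, it remains absolutely irreducible on $G_E$.

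Localize $\TT$ at $\lambda^{-1}(\q)$. Wiles's construction with pseudo-representations then gives $\rho:G_{E,\Sigma}\to\mathrm{GL}_2(\TT)$ with $\lambda\circ\rho=\rho_F$.

The ordinary filtration need not be defined over $\TT$, because ($p$-Dis) can fail over $E$. We therefore let $M_v$ be the largest quotient of $\TT^2$ on which $G_v$ acts by $\epsilon_v$, and put $M=\bigotimes_{v\mid p}M_v$. This module has full support. The ordinary quotients of $L_F$ give a surjection $\mu:M\to R_\q$. Choose $m_0=\otimes m_v$ with $\mu(m_0)=1$, and put $M^0=\ker\mu$.

The module $M^0$ is supported on every component other than $\lambda$. So its Fitting ideal lies in $\mathrm{Ann}(I)$. By \eqref{ann},
\[
-v_\q(b_n)\le\len(M^0/IM^0)=\len\Hom_\TT(M^0,J).
\]

Let $R'=R_\q\oplus J$, with $J$ an ideal of square zero. For $h\in\Hom_\TT(M^0,J)$ define
\[
\partial t=h\big((t-\lambda(t))m_0\big),\qquad\lambda'(t)=(\lambda(t),\partial t),\qquad\mu'(m)=\big(\mu(m),h(m-\mu(m)m_0)\big).
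\]
Then $\lambda':\TT\to R'$ is a ring homomorphism, and $\mu'(tm)=\lambda'(t)\mu'(m)$. The map $m\mapsto\mu'(m\otimes\bigotimes_{v'\ne v}m_{v'})$ gives a free rank one quotient of $\lambda'\circ\rho$ on which $G_v$ acts by the unramified character $\lambda'\circ\epsilon_v$. So $\lambda'\circ\rho$ is an ordinary deformation of $\rho_F$ with fixed determinant. Its class in $H^1(G_{E,\Sigma},\Ad^0L_F\otimes J)$ is linear in $h$ and lies in the image of $H^1(C_n'\otimes J)$.

It remains to bound the kernel of this linear map. Let $e$ be the number of primes above $p$. At each of them, choose a Frobenius lift $g_v$ that fixes $E_0\Q_\infty$. Put $\tau=\prod_v(\delta_F-\epsilon_F)(g_v)\in R$. This is non-zero, since $a_p(F)$ is not constant. Both $e$ and $\tau$ are independent of $n$.

If the class of $h$ is zero, then $\partial$ kills all traces. So $\partial T_v=0$. Differentiating $\mathrm{tr}\,\rho(g_v)=U_v+\det\rho_F(g_v)U_v^{-1}$ gives $\tau\,\partial U_v=0$. If moreover $\partial=0$, then $h$ factors through $M^0/IM$. This is the torsion submodule of $\bigotimes_v(M_v\otimes_\lambda R_\q)$, which is killed by $\tau$ and has at most $2^e$ generators. Therefore $-\Div b_n\le\mathcal S_n+(e+2^e)\Div\tau$.
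\end{proof}

\begin{proof}[Proof of Proposition \ref{stein}]
By \eqref{step2}, Lemma \ref{step3} and \eqref{step1}, we have $\Div\Theta_n\preceq\Div\Delta_n$. By Theorem \ref{t2} and \eqref{diag},
\[
\Theta_n/\Delta_n\sim\prod_\xi\prod_{j=1}^n\ \prod_{\psi\text{ of order }p^j}\psi(\pi(u_\xi)).
\]
Each innermost product lies in $R$. If $\pi(u_\chi)$ were not a unit, the $n$ innermost products with $\xi=\chi$ would be non-units. The divisor of $\Theta_n/\Delta_n$ would then be unbounded, a contradiction.
\end{proof}

\section{Theorem \ref{t3}}\label{s5}

\subsection{Families that meet}
Let $\TT_\Sigma$ be the reduced ordinary Hecke algebra of \cite[\S2.4]{EPW}. Its branches are the families that lift $\bar\rho_F$, with the given residual $\epsilon_F$, and are unramified outside $\Sigma$. Their depletions have a common tame level. The algebra is Gorenstein, so the corresponding module $\mathbb S$ of $\OO[[x]]$-adic cusp forms is isomorphic to $\TT_\Sigma$. The composite $\mathbb S\cong\TT_\Sigma\to R$ is $H_\Sigma$ times the coefficient of $F^\Sigma$, where $H_\Sigma$ generates the congruence ideal of $F$ in $\TT_\Sigma$.

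Write $[\,,]$ for the Hecke-equivariant form of the Petersson pairing. The ratios $[f^\Sigma,f^\Sigma]/[f,f]$ are the values of an element $d_\Sigma\in R$, which is a product of local factors. Its factor at a prime $\ell\nmid N$ is divisible by $g(\Frob_\ell)$, where
\[
g(\sigma)=\mathrm{tr}\,\rho_F(\sigma)^2-\det\rho_F(\sigma)\,(1+\chi_p(\sigma))^2/\chi_p(\sigma).
\]
Ihara's lemma and the freeness of cohomology give
\begin{equation}\label{ihara}
H_\Sigma\sim d_\Sigma H.
\end{equation}
For these facts see \cite[Chapter 2, \S2]{W95} and \cite[\S\S3.3, 3.6--3.8]{EPW}.

\begin{lemma}\label{meet}
Let $F,F'$ be two branches, and let $\varphi:R\to\OO$ and $\varphi':R'\to\OO$ give the same point of $\TT_\Sigma$. Then $\varphi\pi(\theta^\Sigma_{4,3}(F))\sim\varphi'\pi(\theta_{4,3}^\Sigma(F'))$ in $\OO[[\Gamma]]$.
\end{lemma}

\begin{proof}
Recall how $\theta^\nv$ is constructed \cite{H1}. One multiplies the non-dominant family by an Eisenstein family, and takes the trace to the level of the dominant family. One then applies the tame Atkin--Lehner operator, the ordinary projector, and the functional interpolating $H[f,\cdot]/[f,f]$.

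Carry this out with both families depleted, and with the functional $\mathbb S\cong\TT_\Sigma\to R$. By \eqref{ihara}, this functional interpolates $H[f^\Sigma,\cdot]/[f,f]$, up to a unit of $R$. The integral unfolds to the Dirichlet series of the two depleted forms, and the factors at $p$ and $\infty$ are unchanged. So the result is $\theta^\Sigma_{4,3}(F)$, up to a unit. The same holds for $F'$.

At the common point, the two depleted forms coincide, and so do the two functionals. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
Let $F$ and $\chi$ be arbitrary. Let $Z$ be the set of height one primes $\q$ of $R$ such that $\q$ divides $pH_\Sigma$, or $L_\pi$ is not acyclic at $\q R[[\Gamma]]$. This set is finite, since $L_\pi$ is torsion.

Choose an arithmetic point of weight two outside $Z$. Choose $\sigma\in I_p$ in the kernel of its nebentypus, with $\chi_p(\sigma)$ of infinite order. Then
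\[
g(\sigma)=(\delta_F(\sigma)-\chi_p(\sigma))(\delta_F(\sigma)-\chi_p(\sigma)^{-1})
\]
has a simple zero at this point, where $R$ is \'etale over weight space. By Chebotarev's theorem and Hensel's lemma, there is a prime $\ell\notin\Sigma$ such that $g(\Frob_\ell)$ vanishes at a nearby point $\varphi:R\to\OO$, also outside $Z$.

Put $\Sigma'=\Sigma\cup\{\ell\}$. By \eqref{ihara}, $\varphi(H_{\Sigma'})=0$, whereas $\varphi(H_\Sigma)\ne0$. So a branch $F'$ of $\TT_{\Sigma'}$ that is ramified at $\ell$ passes through $\varphi$, say at its point $\varphi'$. The semisimplification of $\rho_{F'}|_{I_\ell}$ is constant in characteristic zero, and it is trivial at $\varphi'$. Hence $F'$ is Steinberg at $\ell$. By Proposition \ref{stein}, its element $u'_\chi$ is a unit.

Now work with $\Sigma'$. The modules $L_\pi$ for $F$ and $F'$ have isomorphic filtered specializations at $\varphi$ and $\varphi'$, by (IRR) and ($p$-Dis). These specializations are torsion, by the choice of $Z$. So the two determinants $\Delta(L_\pi)$ have the same non-zero specialization, up to a unit. By Theorem \ref{t2} and Lemma \ref{meet}, $\varphi\pi(u_\chi)\sim\varphi'\pi(u'_\chi)$, which is a unit.

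Since $u_\chi\in A$ and $\varphi\pi$ is local, $u_\chi$ is a unit. This is \eqref{MC} for $L_{4,3}$, and \eqref{diag} gives \eqref{MC} for $L_{3,2}$. \qed

\appendix
\section{Simultaneous non-vanishing of modular symbols}\label{app}

Let $\F$ be a finite field of odd characteristic. A \emph{symbol} is a function $\phi:\mathbb P^1(\Q)\to\F$, with $\phi(\infty)=0$ and $\phi(x+1)=\phi(x)$, such that for some $M$ and all $\gamma\in\Gamma(M)$ the difference $\phi(\gamma x)-\phi(x)$ is independent of $x$. It is \emph{degenerate} if it is invariant under a congruence subgroup. Linear combinations of rational translates of degenerate symbols are degenerate. A non-degenerate symbol is not constant on any orbit of any congruence subgroup.

Unipotent elements fix a cusp. So, for coprime integers $b$ and $m$,
\begin{equation}\label{moves}
\phi(b/m)\text{ is unchanged by }b\mapsto b+Mm\text{ and by }m\mapsto m+Mb.
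\end{equation}

We use the following consequence of work on Artin's conjecture.

\begin{lemma}\label{artin}
Let $r_1,\dots,r_5$ be distinct primes. Suppose that $16\mid v$, and that $m$ and $(m-1)/2$ are integers prime to $v$. Then for infinitely many primes $q\equiv m\bmod v$, the group generated by the $r_i$ modulo $q$ contains all squares.
\end{lemma}

\begin{proof}
By \cite[Lemma 1]{HB}, there are $\gg x/\log^2x$ primes $q\le x$ in this class such that $(q-1)/2$ has no prime factor below $x^{1/5}$. By the counting lemma of \cite{GM}, the $r_i$ generate a group of order less than $y$ for only $O(y^{6/5})$ primes. Take $y=x^{4/5}$. For the remaining $q$, the index is at most $x^{1/5}$, and so it divides $2$.
\end{proof}

\begin{lemma}\label{prog}
Let $\phi$ be non-degenerate, let $a\ge1$, and let $b_1$ be odd. Every infinite arithmetic progression of positive integers contains an infinite subprogression on which $\phi(s/2^n)\ne0$, for some fixed $s\equiv b_1\bmod2^a$.
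\end{lemma}

\begin{proof}
We may assume that $2^{a+2}\mid M$. Let $M'$ be the odd part of $M$. Let the progression have difference $n_0$, and choose $j\ge v_2(M)$ such that $j+1$ belongs to it. Choose distinct primes $r_0,\dots,r_5$, not dividing $M$, with $r_0\equiv b_1\bmod2^a$ and $r_1\equiv\dots\equiv r_5\equiv1\bmod2^jM$.

The closure of $2^{n_0\Z}$ in $(\Z/M')^\times\times\prod_i\Z_{r_i}^\times$ is open. So it contains all elements congruent to $1$ modulo some $Q=M'(r_0\cdots r_5)^t$, with $t\ge1$.

By non-degeneracy, there are coprime $b$ and $2^jm$ with $\phi(b/2^jm)\ne0$ and
\[
b\equiv r_0\bmod2^jM,\qquad m\equiv2\bmod Q,\qquad m\equiv3\bmod16.
\]
We apply \eqref{moves} five times, preserving these congruences in the first four steps.

\emph{Step 1.} Make $m$ negative.

\emph{Step 2.} Make $|b|$ a prime larger than $|m|+1$ and $Q$. Put $\beta=br_0$, so that $\beta\equiv1\bmod4$. The Jacobi symbol $(\beta/|m|)$ does not change in this step. We choose the sign of $b$ to be equal to it.

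\emph{Step 3.} Both $m$ and $(m-1)/2$ are prime to $v=16MQ|b|$. Replace $m$ by a large prime $q\equiv m\bmod v$ as in Lemma \ref{artin}. By quadratic reciprocity,
\[
(\beta/q)=(m/|\beta|)=\mathrm{sgn}(\beta)\,(\beta/|m|)=1.
\]

\emph{Step 4.} Thus $b/r_0$ is a square modulo $q$. So there is a positive integer $s=r_0\prod_{i\ge1}r_i^{e_i}$ with $s\equiv b\bmod q$. Also $s\equiv b\bmod2^jM$. Replace $b$ by $s$.

\emph{Step 5.} We have $q/2\equiv1\bmod Q$. So $2^e\equiv q/2\bmod M's$ for all $e$ in an infinite progression of multiples of $n_0$. For $n=j+1+e$ we get $2^n\equiv2^jq\bmod Ms$. Hence $\phi(s/2^n)\ne0$.
\end{proof}

\begin{proposition}\label{simul}
Consider finitely many non-degenerate symbols $\phi$, each even or odd, with $\phi(x+\frac12)=-\phi(x)$. For infinitely many $n$ we have
\[
\sum_{b\in(\Z/2^n)^\times}\nu(b)\phi(b/2^n)\ne0
\]
for all these $\phi$ and all primitive characters $\nu:(\Z/2^n)^\times\to\overline\F^\times$ with the same parity as $\phi$.
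\end{proposition}

\begin{proof}
We use Washington's device of taking a trace. Enlarge $\F$ so that $\F\cap\mu_{2^\infty}=\mu_{2^a}$ with $a\ge2$. For $\zeta$ of order $2^a$, put $\phi_\zeta(x)=\sum_{j\bmod2^a}\zeta^j\phi(x+j/2^a)$. The sum of the $\phi_\zeta$ is $2^a\phi$. So for each $\phi$ we can fix a $\zeta$ with $\phi_\zeta$ non-degenerate.

Apply Lemma \ref{prog} successively to all these $\phi_\zeta$ and all odd classes $b_1$ modulo $2^a$. Let $n\ge2a$ lie in the resulting progression. Given $\phi$ and $\nu$, define $b_1$ by $\nu(1+2^{n-a})=\zeta^{b_1}$, and take $s\equiv b_1\bmod 2^a$ with $\phi_\zeta(s/2^n)\ne0$.

A $2$-power root of unity outside $\F$ has trace zero to $\F$. Also $\nu(b)\in\F$ exactly when $b\equiv\pm1\bmod2^{n-a}$. So the trace to $\F$ of $\nu(s)^{-1}\sum_b\nu(b)\phi(b/2^n)$ is a power of $2$ times $\phi_\zeta(s/2^n)$, which is non-zero.
\end{proof}

\begin{thebibliography}{MTT}
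\bibitem[AS]{AS} A. Ash, G. Stevens, Modular forms in characteristic $\ell$ and special values of their $L$-functions, Duke Math. J. 53 (1986).
\bibitem[CH]{CH} S.-Y. Chen, M.-L. Hsieh, On primitive $p$-adic Rankin--Selberg $L$-functions, Adv. Stud. Pure Math. 86 (2020).
\bibitem[Da]{Da} S. Dasgupta, Factorization of $p$-adic Rankin $L$-series, Invent. Math. 205 (2016).
\bibitem[dS]{dS} E. de Shalit, \emph{Iwasawa theory of elliptic curves with complex multiplication}, Academic Press, 1987.
\bibitem[DHI]{DHI} K. Doi, H. Hida, H. Ishii, Discriminant of Hecke fields and twisted adjoint $L$-values for $\mathrm{GL}(2)$, Invent. Math. 134 (1998).
\bibitem[EPW]{EPW} M. Emerton, R. Pollack, T. Weston, Variation of Iwasawa invariants in Hida families, Invent. Math. 163 (2006).
\bibitem[Gi]{Gi} R. Gillard, Fonctions $L$ $p$-adiques des corps quadratiques imaginaires et de leurs extensions ab\'eliennes, J. reine angew. Math. 358 (1985).
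\bibitem[GM]{GM} R. Gupta, M. R. Murty, A remark on Artin's conjecture, Invent. Math. 78 (1984).
\bibitem[HB]{HB} D. R. Heath-Brown, Artin's conjecture for primitive roots, Quart. J. Math. 37 (1986).
\bibitem[H1]{H1} H. Hida, A $p$-adic measure attached to the zeta functions associated with two elliptic modular forms II, Ann. Inst. Fourier 38 (1988).
\bibitem[H2]{H2} H. Hida, Modules of congruence of Hecke algebras and $L$-functions associated with cusp forms, Amer. J. Math. 110 (1988).
\bibitem[HT]{HT} H. Hida, J. Tilouine, Anti-cyclotomic Katz $p$-adic $L$-functions and congruence modules, Ann. Sci. \'Ec. Norm. Sup. 26 (1993).
\bibitem[JLK]{JLK} J. Johnson-Leung, G. Kings, On the equivariant main conjecture for imaginary quadratic fields, J. reine angew. Math. 653 (2011).
\bibitem[KS]{KS} M. Kim, H.-S. Sun, Modular symbols and modular $L$-values with cyclotomic twists, preprint.
\bibitem[KLZ]{KLZ} G. Kings, D. Loeffler, S. L. Zerbes, Rankin--Eisenstein classes and explicit reciprocity laws, Camb. J. Math. 5 (2017).
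\bibitem[KRV]{KRV} D. Kundu, J. Ray, S. Vigni, Euler systems and the symmetric square of a Hida family, arXiv:2607.12679.
\bibitem[LZ1]{LZ1} D. Loeffler, S. L. Zerbes, Iwasawa theory for the symmetric square of a modular form, J. reine angew. Math. 752 (2019).
\bibitem[LZ2]{LZ2} D. Loeffler, S. L. Zerbes, An Euler system for the adjoint of a modular form, arXiv:2312.04665.
\bibitem[MTT]{MTT} B. Mazur, J. Tate, J. Teitelbaum, On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer, Invent. Math. 84 (1986).
\bibitem[MW]{MW} B. Mazur, A. Wiles, Class fields of abelian extensions of $\Q$, Invent. Math. 76 (1984).
\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[NT]{NT} J. Newton, J. Thorne, Adjoint Selmer groups of automorphic Galois representations of unitary type, J. Eur. Math. Soc. 25 (2023).
\bibitem[Pa]{Pa} B. Palvannan, On Selmer groups and factoring $p$-adic $L$-functions, arXiv:1605.01026.
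\bibitem[Ru]{Ru} K. Rubin, The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields, Invent. Math. 103 (1991).
\bibitem[TU]{TU} J. Tilouine, E. Urban, Integral period relations and congruences, arXiv:1811.11166.
\bibitem[Ur]{Ur} E. Urban, Selmer groups and the Eisenstein--Klingen ideal, Duke Math. J. 106 (2001).
\bibitem[W1]{W88} A. Wiles, On ordinary $\lambda$-adic representations associated to modular forms, Invent. Math. 94 (1988).
\bibitem[W2]{W90} A. Wiles, The Iwasawa conjecture for totally real fields, Ann. of Math. 131 (1990).
\bibitem[W3]{W95} A. Wiles, Modular elliptic curves and Fermat's last theorem, Ann. of Math. 141 (1995).
\bibitem[Xu]{Xu} R. Xu, Higher-rank Euler system arguments without big-image hypotheses, arXiv:2612.43967.
\end{thebibliography}
\end{document}
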